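# The least index of the systole function and the dimension of the Thurston spine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the least Morse index of a critical point of the systole function on $\mathcal M_{g,n}$ is comparable to $(g+n)/\log\left(2+\frac{g}{n+1}\right)$, uniformly in $g$ and $n$. For closed surfaces of every large genus, the least index and the codimension of the Thurston spine both lie between $3.52\,g/\log g$ and $7.06\,g/\log g$. We also prove an asymptotically sharp inequality between the index of a critical point and its systole. The main step is a construction of critical points that uses neither symmetry nor arithmetic.

## 1. Introduction

Let $\mathcal T_{g,n}$ be the Teichmüller space of hyperbolic surfaces of genus $g$ with $n$ cusps, where $3g-3+n>0$. The *systoles* of $X\in\mathcal T_{g,n}$ are its shortest closed geodesics, and $\operatorname{sys}(X)$ is their length.

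Akrout [Ak] proved that $\operatorname{sys}$ is a topological Morse function. A point is critical exactly when the differentials $d\ell_\gamma$ of the lengths of its systoles satisfy a linear relation with all coefficients positive. Its index is then the rank of these differentials. Let $\mu(g,n)$ be the least index of a critical point.

A set of geodesics *fills* if its complement consists of discs and once-punctured discs. The *Thurston spine* $\mathcal P_g\subset\mathcal T_{g,0}$ is the set of surfaces whose systoles fill [Th]. Let $\operatorname{Fill}(g)$ be the least number of systoles of a surface in $\mathcal P_g$.

### Previous results

*Upper bounds.* Schmutz Schaller [S2] proved $\mu(g,0)\le 2g-1$ and suggested that equality might hold. Fortier Bourque [FB1, FB2] showed that $\liminf\mu(g,0)/g=0$, and that $\dim\mathcal P_g$ can exceed $4g-5$.

After [IM, M1], Mathieu [M2] used congruence covers to prove $\operatorname{Fill}(g)<11.86\,g/\log g$ for an infinite, sparse set of genera. As noted there, the best bound known for all genera was still $\operatorname{Fill}(g)\le 2g$.

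*Lower bounds.* Chen [C1] gave the bound $\mu(g,n)\ge C\log\log(g+n)$. Anderson, Parlier and Pettet [APP] showed that at least $(\pi-o(1))g/\log g$ systoles are needed to fill a closed surface. Gao, Wang and Wang [GWW] found the least length of a filling multigeodesic on a closed surface.

### New results

Put
$$s=2\log(1+\sqrt2),\qquad c_0=2s=3.5254\ldots,\qquad n'=\max(n,1),$$
$$\Lambda(g,n)=\min\{\log g,\ 2\log(g/n')\}.$$

**Theorem A.** *There is a universal constant $C$ such that, for all $(g,n)$,*
$$\frac1C\cdot\frac{g+n}{\log\left(2+\frac g{n+1}\right)}\le\mu(g,n)\le C\cdot\frac{g+n}{\log\left(2+\frac g{n+1}\right)}.$$
*Moreover, as $g/(n+1)\to\infty$,*
$$(c_0-o(1))\frac g{\Lambda(g,n)}\le\mu(g,n)\le(2c_0+o(1))\frac g{\Lambda(g,n)}.$$

**Theorem B.** *As $g\to\infty$ through all integers, both $\operatorname{codim}\mathcal P_g$ and $\operatorname{Fill}(g)$ lie between $(c_0-o(1))g/\log g$ and $(2c_0+o(1))g/\log g$. In particular, $\dim\mathcal P_g=6g-\Theta(g/\log g)$.*

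**Theorem C.**

1. *Every critical point $X\in\mathcal T_{g,n}$ satisfies*
$$(\operatorname{ind}X+1)\operatorname{sys}(X)\ge c_0(2g-2+n)-2.$$
2. *This is asymptotically sharp. Along any sequence of triples $(g,n,\ell)$ with $\ell\to\infty$ and $\ell\le\Lambda(g,n)$, there are critical points in $\mathcal T_{g,n}$ with systole $(1+o(1))\ell$, with exactly $N=(2c_0+o(1))g/\ell$ systoles, and with index $N-1$.*

For closed surfaces, the lower bounds on $\operatorname{Fill}$ and $\mu$ also follow from [GWW] and Carathéodory's theorem; compare the discussion of [S2, Lemma 9] in [AII]. The main new points are the upper bounds in every signature and the lower bound on $\operatorname{codim}\mathcal P_g$. The latter requires a rank estimate at non-critical points.

We do not close the remaining factor 2. By Theorem C(1), lowering the constant $2c_0$ for $\mu(g,0)$ would produce surfaces of systole at least $(1+\eta)\log g$, for some $\eta>0$, in every large genus. The best such bound we know of is $(1-o(1))\log g$ [Ca].

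### Method

We build a system of curves with the least number of crossings that allows it to fill. Each curve has $m$ or $m+1$ crossings, and every other loop is long (§§4–5). We put a hyperbolic quadrilateral at each crossing, with shape determined by weights $w_i$ on the curves. The relation $\sum w_i\,d\ell_i=0$ then holds for any weights (§7). A nonlinear Perron–Frobenius equation makes all the lengths equal, and an expander built into the system keeps its solution nearly constant (§6).

Several ideas are borrowed. The switching argument goes back to Erdős and Sachs [ES]. Coding geodesics by nonnegative matrices follows Brooks–Makover [BM] and Petri–Walker [PW], and the divisor count in Lemma 4.1 comes from [PW]. Adding crossings in pairs is in the spirit of Xuong [Xu]. In the cusped case, our Minkowski vectors are decorations in the sense of Penner [Pe].

## 2. Relations between length differentials

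Realise $\mathbb H^2$ as the hyperboloid in $\mathbb R^{2,1}$, with quadratic form $x^2+y^2-z^2$. Let $\gamma_1,\dots,\gamma_N$ be distinct simple closed geodesics on $X$. A *chamber* is a component of the complement of their lifts to $\mathbb H^2$.

**Lemma 2.1.** *The relation $\sum a_i\,d\ell_{\gamma_i}=0$ holds if and only if there is a $\pi_1X$-equivariant map $F\mapsto\xi_F$ from chambers to $\mathbb R^{2,1}$ such that*
$$\xi_{F'}-\xi_F=a_i\nu$$
*whenever $F$ and $F'$ are adjacent along a lift of $\gamma_i$. Here $\nu$ is the unit normal of that lift pointing towards $F'$.*

*Proof.* By Wolpert's duality [Wo], the relation is equivalent to $\sum a_i\tau_i=0$, where $\tau_i$ is the infinitesimal twist along $\gamma_i$. The tangent space $T_X\mathcal T_{g,n}$ embeds in $H^1(\pi_1X,\mathfrak{sl}_2\mathbb R)=H^1(\pi_1X,\mathbb R^{2,1})$.

Fix a chamber $F_0$. Let $\beta(F)$ be the sum of the vectors $a_i\nu$ over the lifts crossed on the way from $F_0$ to $F$. Up to a fixed nonzero factor, $\sum a_i\tau_i$ is represented by the usual twist cocycle $h\mapsto\beta(hF_0)$; see [Go].

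The maps with the prescribed jumps are $\xi_F=\xi+\beta(F)$ with $\xi\in\mathbb R^{2,1}$. We have $\beta(hF)=\beta(hF_0)+h\beta(F)$. So such a map is equivariant exactly when $\beta(hF_0)=h\xi-\xi$ for all $h$. $\square$

We also need the following classical fact.

**Lemma 2.2.** *If $N\ge1$ and $\sum a_i\,d\ell_{\gamma_i}=0$ with all $a_i>0$, then the $\gamma_i$ fill.*

*Proof.* Otherwise some simple closed geodesic $\delta$ crosses none of them. Riera's formula [Ri] gives $\langle d\ell_\delta,d\ell_{\gamma_i}\rangle_{WP}>0$ for all $i$, which contradicts the relation. $\square$

## 3. Lower bounds

For a finite nonempty set $B$ of simple closed geodesics on $X$, put
$$k(B)=\sum_Z\max(0,-\chi(Z)),$$
where $Z$ runs over the components of $X\setminus\bigcup B$. Then $2\pi k(B)$ is the total area of the convex cores of these components. In particular, $k(B)$ does not increase when curves are added to $B$.

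**Lemma 3.1.** *If $B$ has total length $\mathcal L$ and $\bigcup B$ has $b$ components, then*
$$\mathcal L+2b\ge c_0\big(|\chi(X)|-k(B)\big).$$

*Proof.* Perturb the curves near multiple points so that all crossings are double. This adds only discs to the complement and changes the length arbitrarily little.

Whenever a complementary disc lies opposite a different region at a crossing, smooth the crossing so as to merge the two regions. This does not change the topology of the non-disc regions, which remain $\pi_1$-injective. It does not disconnect a component of the graph, because the boundary of the disc still joins the two new strands.

When the process stops, each disc is opposite itself at all its corners. It therefore borders every edge of one component of the graph. Hence the number $f$ of discs is at most $2b$.

The graph now has $v$ vertices, $2v$ edges, and possibly some circles without vertices. Put $A=|\chi(X)|-k(B)$. Euler's formula gives $v=A+f$.

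Lift each boundary curve $\alpha$ of each region to $\mathbb H^2$, and choose a point $p\in\partial\mathbb H^2$ fixed by its holonomy. For the two sides of a circle without vertices, make the same choice. In half-plane coordinates with $p=\infty$, let $\omega_p=dx/y$.

The form $\omega_p$ is a primitive of the area form. It is invariant under the holonomy and vanishes on geodesics ending at $p$. Thus $\int_\alpha\omega_p$ is the signed area between $\alpha$ and the closed geodesic, cusp or point to which $\alpha$ is homotopic. Summing over all regions gives
$$2\pi A=\sum_\alpha\int_\alpha\omega_p.$$

Circles contribute zero to this sum. An edge contributes the integral of a form $\omega_p-\omega_q$ along one of its lifts. This form is closed, so we may replace the lift by the geodesic segment with the same endpoints.

On a geodesic, $\omega_p$ is either zero or $\pm\operatorname{sech}t\,dt$ for a suitable arclength parameter $t$. So an edge of length $l$ contributes at most
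$$4\int_0^{l/2}\operatorname{sech}t\,dt\le\pi+\sqrt2\,(l-s).$$
The right side is the tangent line to the concave left side at $l=s$. Therefore $2\pi A\le2\pi v+\sqrt2(\mathcal L-2vs)$, which rearranges to
$$\mathcal L\ge c_0A-(\sqrt2\pi-c_0)f.$$
Since $0<\sqrt2\pi-c_0<1$, the lemma follows. $\square$

*Proof of Theorem C(1).* By Carathéodory's theorem, some set of at most $\operatorname{ind}X+1$ systoles satisfies a positive relation. This set fills by Lemma 2.2. Apply Lemma 3.1 with $k(B)=0$ and $b=1$. $\square$

At a general point of the spine there is no positive relation, so another argument is needed. Enlarging the filled subsurface need not increase the rank: at the minimum of $\ell_\alpha+\ell_\beta$ for a filling pair, $d\ell_\alpha=-d\ell_\beta$. For this reason we cannot use the rank lemma of [C1, §4].

**Proposition 3.2.** *Let $X\in\mathcal P_g$ have systole $\ell$, and let $r$ be the rank of the length differentials of its systoles. Then*
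$$r\,(\ell+C\sqrt\ell)\ge c_0(2g-2)$$
*for a universal constant $C$.*

*Proof.* Since two systoles cross, the collar lemma gives $\ell>1$. Choose a set $B$ of $r$ systoles whose differentials form a basis of the span. Let $Z$ be a complementary region of $B$ with $\chi(Z)<0$. Choose a nonsimple closed geodesic $\delta\subset Z$, and a systole $\gamma=\gamma_Z$ that crosses $\delta$. Then $\gamma\notin B$.

*Claim 1: $\gamma$ cuts $Z$ into discs and annuli.*

There is a relation on $B\cup\{\gamma\}$ in which $\gamma$ has coefficient 1. Let $\xi$ be the map given by Lemma 2.1. Suppose that a component of $Z\setminus\gamma$ has negative Euler characteristic. Lift it to a chamber $F$ inside a lift $\widetilde Z$ of $Z$. The stabiliser of $F$ is nonelementary, so $\xi_F=0$.

The stabiliser of $\widetilde Z$ cannot preserve $F$. If it did, the convex set $\overline F$ would contain a lift of $\delta$, and that lift is crossed by a lift of $\gamma$. So there is another chamber $F'\subset\widetilde Z$ with $\xi_{F'}=0$.

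A geodesic segment from $F$ to a point $q\in F'$ stays in $\widetilde Z$, so it crosses only lifts of $\gamma$. Their normals $\nu_j$ satisfy $\langle\nu_j,q\rangle>0$. This contradicts $\sum\nu_j=\xi_{F'}-\xi_F=0$, and proves Claim 1.

*Claim 2: if $Z$ has perimeter $P$, then $-\chi(Z)\le89(P/\ell)^2$.*

Cutting along an arc raises the Euler characteristic by one. By Claim 1, the arcs of $\gamma\cap Z$ therefore represent at least $-\chi(Z)$ homotopy classes, where endpoints may slide on $\partial Z$. At most 8 of these arcs have length at least $\ell/8$.

Each boundary curve of $Z$ has length at least $\ell$. So $\partial Z$ can be divided into at most $9P/\ell$ intervals of length at most $\ell/8$. Two arcs shorter than $\ell/8$ that join the same pair of intervals are homotopic, because they close up to a loop shorter than $\ell$. Hence $-\chi(Z)\le8+81(P/\ell)^2$, which proves Claim 2.

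The perimeters of all the regions sum to $2r\ell$. Form $B'$ by adding $\gamma_Z$ to $B$ for every $Z$ with $\chi(Z)<0$ and $P\ge\ell^{3/2}$. The two claims give
$$|B'|\le r(1+2/\sqrt\ell),\qquad k(B')\le 89\,\ell^{-1/2}\cdot 2r\ell=178\,r\sqrt\ell.$$
Now apply Lemma 3.1 to $B'$. $\square$

## 4. Parameters and words

Sections 4–7 prove Theorem C(2). Fix $0<\varepsilon\le1/20$. Fix also an integer $d\ge20$, depending only on $\varepsilon$, to be specified in §7. All statements are made far enough along the given sequence $(g,n,\ell)$.

Let $m$ be the largest odd integer with $ms\le(1-2\varepsilon)\ell$, and put
$$V=2g-2+n',\qquad T=\left\lceil(1+\sqrt2)^{(1+\varepsilon)m}\right\rceil.$$
Then $m\to\infty$. Since $\ell\le\Lambda(g,n)$, we have $T^2=O(g^{1-\varepsilon})$ and $T=O((g/n')^{1-\varepsilon})$.

We consider words in the letters
$$L=\begin{pmatrix}1&\sqrt2\\0&1\end{pmatrix},\qquad S=\begin{pmatrix}\sqrt2&1\\1&\sqrt2\end{pmatrix},\qquad R=\begin{pmatrix}1&0\\\sqrt2&1\end{pmatrix}.$$
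Each letter is entrywise at least $I$, so deleting letters does not increase any entry of a product. Each letter has operator norm at most $1+\sqrt2$, and $\operatorname{tr}S^j>(1+\sqrt2)^j$.

A word is *pure* if it is $L^j$ or $R^j$ with $j\ge0$. Write $\|U\|$ for the sum of the entries of $U$, and $|U|$ for its length. Then $\|U\|\ge|U|+2$.

A non-pure word contains $S$, $LR$ or $RL$, so all its entries are at least 1. Rotating that subword to the front also shows that
$$\operatorname{tr}U\ge|U|\qquad\text{for non-pure }U.\tag{1}$$

A cyclic word is **bad** if it has length at most $T$, is not a power of $S$, and satisfies at least one of the following:

- its trace is at most $T$;
- it is a pure word followed by one letter.

Deleting letters $S$ from a bad word leaves a bad word.

Let $\mathcal W$ be the set of words of length at most $T$ and trace at most $2T$. It contains all rotations of bad words, and it is closed under deleting letters.

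**Lemma 4.1.** $T\le|\mathcal W|\le T^{2+o(1)}$.

*Proof.* There are $2T+1$ pure words in $\mathcal W$. As Möbius maps, the three letters send $(0,\infty)$ to disjoint subintervals. So a word is determined by its matrix.

The entries of a non-pure word are positive and lie in $\mathbb Z\cup\sqrt2\,\mathbb Z$. There are $O(T^2)$ choices for the diagonal. The determinant then fixes the product of the other two entries, and the divisor bound leaves $T^{o(1)}$ choices for them. $\square$

**Lemma 4.2.** *Let $W=UYU'Y'$ be a bad cyclic word with $Y,Y'$ nonempty, and let $J,J'$ be letters. Suppose that neither $UJ$ nor $U'J'$ equals $S^j$ with $j<m$. Then $UJ$ or $U'J'$ is bad.*

*Proof.* Both words are shorter than $W$. If $U$ or $U'$ is pure, we are done.

Otherwise $W$ is not a pure word followed by one letter. So $\operatorname{tr}(UU')\le\operatorname{tr}W\le T$.

Suppose that $U'J'$ is a power of $S$. Then $U'\ge S^2\ge J$ entrywise, so $\operatorname{tr}(UJ)\le T$. Also $UJ$ is not a power of $S$, since $\operatorname{tr}S^{2m-2}>T$. Thus $UJ$ is bad. The case where $UJ$ is a power of $S$ is symmetric.

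In the remaining case, the inequality $xy\ge x+y-1$ for $x,y\ge1$ gives
$$\|U\|+\|U'\|\le\operatorname{tr}(UU')+4\le T+4.$$
Say $\|U\|\le\|U'\|$. Then $\operatorname{tr}(UJ)\le\sqrt2\|U\|\le(T+4)/\sqrt2\le T$. $\square$

Put $Q=100|\mathcal W|$, and choose an even integer $N$ such that
$$Q\le r_*:=(m+1)N-2V\le2Q.$$
Our choices give
$$N\sim\frac{4g}m,\qquad Q\le g^{1-\varepsilon/2},\qquad 2Q\le e^{2m},\qquad n'Tm=o(N),\qquad m^2=o(T).\tag{2}$$

## 5. The curve system

Take $N$ oriented annuli, with marked points called *slots* on their core curves. Match the slots in pairs. Plumb the annuli at each pair, in one of the two ways compatible with the orientations. We call the result a *system*.

A system is an oriented surface that retracts onto a 4-valent graph $\Gamma$, the union of the $N$ *curves*. The boundary circles of this surface are its *faces*. The *intersection graph* $G$ has one vertex for each curve and one edge for each crossing.

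Walks in $\Gamma$ never backtrack, and closed walks do not backtrack cyclically. The *word* of a walk records a left turn $L$, a straight passage $S$ or a right turn $R$ at each interior vertex. A closed walk has a cyclic word, and we call the walk bad if this word is bad. A system is **good** if it has no bad closed walk.

**Proposition 5.1.** *There is a good connected system with $N$ curves, $V$ crossings and $n'$ faces, and hence of genus $g$, with the following properties.*

1. *The graph $G$ is simple, and the least nonzero eigenvalue of its combinatorial Laplacian is at least $d/2$.*
2. *There is a set $D$ of $r_*$ curves with $m$ crossings each, and every other curve has $m+1$ crossings.*
3. *Each curve crosses at most one curve of $D$.*

Throughout the construction, each curve has $m$ or $m+1$ slots. Two properties then follow from goodness alone.

- Every face has length greater than $T$, because its word is pure.
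- The graph $G$ is simple. A loop or double edge in $G$ would give a closed walk with a turn and with length at most $m+1$. Its trace would be at most $2(1+\sqrt2)^{m+1}\le T$.

Two edges of $\Gamma$ are *near* if they are the first and last edges of a walk with word in $\mathcal W$. Otherwise they are *far*. This relation is symmetric, since reversing a walk transposes its matrix. Each edge is near at most $2|\mathcal W|$ edges, including itself.

We will use the following observation twice.

> $(*)$ If a walk visits a vertex twice, endpoints included, then a shortest subwalk with equal endpoints closes up to a closed walk. Its cyclic word is $UJ$, where $U$ is the word of the subwalk and $J$ is a letter. This word is not $S^j$ with $j<m$.

### Step 1. An expander and $n'-1$ faces

There is a $d$-regular graph on $N$ vertices with girth greater than $3d$ and Laplacian gap at least $d/2$. Indeed, a random $d$-regular graph has second adjacency eigenvalue at most $2\sqrt{d-1}+1$ with probability tending to 1 [Fr]. It has girth greater than $3d$ with probability bounded away from 0 [Bo]. Call this graph the *skeleton*, and identify its vertices with the curves.

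Give each curve $m$ slots, indexed by $\mathbb Z/m$, and put $k=\lfloor m/2d\rfloor$. Realise the edges of the skeleton by crossings that use the slots $k,2k,\dots,dk$.

By (2), we can choose $(n'-1)(T+1)$ curves at pairwise skeleton distance greater than $3d$. Arrange them in $n'-1$ cyclic lists of length $T+1$. In each list, match slot $0$ of each curve with slot $-1$ of the next. Plumb so that the edges from slot $-1$ to slot $0$ form a closed walk with word $L^{T+1}$. This walk runs along a face.

We call these curves, edges and faces *planted*. All other faces are *free*. The crossings chosen so far are *frozen*.

**Claim.** *However the remaining slots are matched, every bad closed walk turns at an unfrozen crossing.*

Suppose that a bad closed walk turns only at frozen crossings. Its word has at most $1.1m$ letters $S$. Each turn at a skeleton crossing is followed by at least $k-1$ letters $S$, so there are at most $3d$ such turns. Also, at most one straight segment of the walk goes all the way round a curve.

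The successive turns therefore give a closed path in the frozen part of $G$ with at most one backtrack. This path contains a cycle of length at most $T$, with at most $3d$ skeleton edges.

The cycle cannot consist only of skeleton edges, by the girth bound. It cannot be a planted cycle, since those have length $T+1$. It cannot use both kinds of edges, by the spacing of the planted curves. This proves the claim.

### Step 2. Removing bad walks

Match the remaining slots, which is possible since $N$ is even. Do so in a way that minimises $(b_1,\dots,b_T)$ lexicographically, where $b_j$ is the number of bad closed walks of length $j$. We show that the resulting system is good.

Suppose not. Take a shortest bad closed walk, of length $j$ say. It turns at an unfrozen crossing $x$. There are at least $(m-d-2)N/2>16|\mathcal W|$ unfrozen crossings. So there is one, $y$, all of whose edges are far from all the edges at $x$.

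Rematch the four slots of $x$ and $y$, pairing each slot of $x$ with a slot of $y$. The set of edges is unchanged.

Suppose that a bad closed walk of the new system turns at a new crossing. Cut it at all such turns. The pieces are walks of the old system, with words in $\mathcal W$ and endpoints in $\{x,y\}$. No piece joins $x$ to $y$. A piece ending at $x$ is followed by one starting at $y$, and conversely. Hence there are at least two pieces, and each has equal endpoints.

By $(*)$ and Lemma 4.2, the old system has a strictly shorter bad closed walk. So the new walk has length greater than $j$.

Thus every bad closed walk of length at most $j$ in the new system is an old one that turns at neither $x$ nor $y$. The switch decreases $b_j$ and keeps $b_1=\dots=b_{j-1}=0$. This contradicts minimality.

### Adding a crossing

To *cross* two edges is to put a new slot at the midpoint of each and to plumb there.

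**Lemma 5.2.** *Crossing two far edges $e,e'$ of a good system, with either plumbing, gives a good system.*

*Proof.* Consider a bad closed walk in the new system. Delete from its word the letters $S$ that occur at the new crossing. The resulting word $W$ is still bad. If the walk never turns at the new crossing, then $W$ is the word of an old closed walk, which is impossible.

Otherwise cut the walk at those turns, and extend the end half-edges of each piece to full old edges. The pieces become old walks whose words are disjoint subwords of $W$. Each begins and ends with $e$ or $e'$.

Since $e$ and $e'$ are far, each piece begins and ends with the same edge. A turn at the new crossing exchanges $e$ and $e'$, so there are at least two pieces. Now $(*)$ and Lemma 4.2 give an old bad closed walk, a contradiction. $\square$

The midpoint of an edge gives two *marks* on the faces, one on each side. The *type* of the edge is the unordered pair of faces that contain these marks. The two faces may coincide.

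Label the marks of $e$ by $1,3$ and those of $e'$ by $2,4$. Let $A_t$ be the boundary arc from mark $t$ to the next of these four marks, which we call $\sigma(t)$. After crossing, $A_t$ is followed by $A_{\sigma(t)+1}$ for one plumbing, and by $A_{\sigma(t)-1}$ for the other. Indices are taken modulo 4. Composing these permutations gives the following rules.

- **(a)** Suppose that the marks lie on four faces, or that they lie on two faces and the types differ. Then $\sigma$ is the identity, $(13)(24)$ or a 3-cycle. Some plumbing merges all these faces into one.
- **(b)** Suppose that the types are $\{F,F\}$ and $\{F_1,F_2\}$, with $F,F_1,F_2$ distinct. Then the two arcs of $F$ join $F_1$ and $F_2$ respectively, giving two faces. Either assignment of the arcs can be chosen.
- **(c)** Suppose that the types are $\{F,F_1\}$ and $\{F,F_2\}$, with $F,F_1,F_2$ distinct. Then either chosen arc of $F$ closes up to a face, and the other three arcs form a second face.
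- **(d)** Suppose that all four marks lie on one face. If the two pairs interlace, some plumbing gives two faces, each made of two opposite arcs. If they do not interlace, either arc between a mark of $e$ and a mark of $e'$ can be closed up to a face, and the other three arcs form a second face.

In particular, crossing two edges of different types can always be done so as to reduce the number of faces.

### Step 3. Merging the free faces

We choose one non-planted edge on each curve, called its *port*, so that each free face carries at least six port marks.

This is possible by Hall's theorem. No two consecutive edges of a free face are planted, so each free face has at least $T/2$ non-planted edge-sides. Each curve has $2m$ edge-sides. Hence any $j$ free faces run along non-planted edges of at least $jT/4m\ge6j$ curves.

From now on we cross only far pairs of ports, so the system stays good and the planted faces are unaffected. A port disappears when it is crossed, and its curve is then called *used*. The *size* of a face is the number of marks of remaining ports on it. We maintain the following invariant.

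> Every free face has size at least 6, except possibly one face of size 5.

Two ports *conflict* if they are near, or if they share a face of size less than 14. Each port conflicts with at most $2|\mathcal W|+26=o(N)$ ports.

There are initially at most $2mN/T$ faces, and every move in this step reduces their number. So only $o(N/m)$ curves are used during this step. In particular, the graph of non-conflicting pairs of ports stays connected, since its minimum degree exceeds half its order.

While the ports do not all have the same type, choose a non-conflicting pair of different types. Such a pair exists by connectedness. If there is a face of size 5, take the first port on that face; any non-conflicting partner then has a different type. Cross the pair as follows.

- In case (a), the merged face has size at least $5+6-4=7$.
- In case (b), one arc of $F$ contains at least two other marks. Join that arc to the smaller of $F_1,F_2$. The new sizes are at least 6 and 5.
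- In case (c), $F$ has size at least 14. Close up the arc of $F$ with more marks. The new sizes are at least 6 and 9.

The face of size 5, if there is one, always takes part in the move. So the invariant is preserved.

When this process stops, all ports have the same type. There is then either one free face, or there are two and each port has a mark on both.

In the second case, choose an unused non-planted curve $\gamma$ that crosses only unused non-planted curves. It exists because only $o(N/m)$ curves are used or planted. The faces on the left of the $m$ edges of $\gamma$ are free. Since $m$ is odd, two consecutive ones coincide. So some edge leaving $\gamma$ has the same face on both sides.

Move the port of that edge's curve to that edge, and cross it with a far port. By rule (a), we obtain a single free face.

The system now has exactly $n'$ faces.

### Step 4. Reaching the prescribed genus

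**Lemma 5.3.** *Suppose that the system is good and has one free face. Given a port $e$ and a set of at least $Q$ ports, we can use up $e$ and three ports of the set in two crossings, so that the system is again good and has one free face.*

*Proof.* Choose greedily 49 ports of the set that are pairwise far and far from $e$. Read the free face starting at one mark of $e$. The other mark of $e$ divides it into two intervals. At least 17 of the 49 ports have the same number of marks in the first interval.

The mark pairs of two ports are interlaced, nested or disjoint. Since the Ramsey number $R(3,3,3)$ is 17, three of these ports $a,b,c$ have their marks in one of the patterns
$$abcabc,\qquad abccba,\qquad aabbcc.$$
The second mark of $e$ lies before the pattern or after it, or, in the first two patterns only, exactly in its middle.

Cross $a$ with $c$. By rule (d), we can do this so as to obtain two free faces, one of which contains a mark of $b$ and no mark of $e$. So $b$ and $e$ now have different types.

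They are still far. Indeed, a walk from $b$ to $e$ is either an old walk, or has an initial segment that gives an old walk from $b$ to $a$ or $c$. Cross $b$ with $e$ using rule (a). $\square$

Since $Qm^2=o(N)$, we can *reserve* $6Q$ unused curves such that no curve crosses two of them.

When $r$ ports remain, the system has $((m+1)N-r)/2$ crossings. If it has $n'$ faces, Euler's formula shows that this number has the same parity as $n'$, and hence as $V$. So $r\equiv r_*\pmod4$.

Apply Lemma 5.3 repeatedly until $r=r_*$, with the following choices.

- Take $e$ unreserved whenever possible.
- Take the set to be the unreserved ports if at least $Q$ of them remain, and the reserved ports otherwise.

At most $3Q$ reserved ports are used before the unreserved ones run out. Since $Q\le r_*\le2Q$, the process reaches $r=r_*$, and all the remaining ports are then reserved.

The system now has $V$ crossings. Let $D$ be the set of unused curves. These have gained no crossings, so property 3 holds. The graph $G$ contains the skeleton, which gives connectedness and the spectral gap. This proves Proposition 5.1. $\square$

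## 6. Equalising the lengths

Write $i\sim j$ for adjacency in $G$. For $h\in\mathbb R^N$, put $(\Delta h)_i=\sum_{j\sim i}(h_i-h_j)$, and let $\bar h$ be the mean of $h$.

The function $\phi(t)=2\operatorname{arcsinh}(e^t)$ is positive and convex, with $0<\phi'<2$. It is concave as a function of $e^t$. Hence
$$s+\sqrt2\,t\le\phi(t)\le s+\sqrt2\,(e^t-1).\tag{3}$$

**Lemma 6.1.** *For each $\zeta\in[0,1/N]^N$, there is a unique pair $(u,\ell_*)\in\mathbb R^N\times\mathbb R$ with $\max u=0$ and*
$$\sum_{j\sim i}\phi(u_j-u_i)=\ell_*+\zeta_i\qquad\text{for all }i.\tag{4}$$
*It depends continuously on $\zeta$. Uniformly in $\zeta$,*
$$s(m+1)-o(1)\le\ell_*\le s(m+1),\qquad -9/d\le u_i\le0.$$

*Proof.* *Existence.* Put $E_i(u)=\sum_{j\sim i}\phi(u_j-u_i)-\zeta_i$. Since $G$ is connected, the function $\max_iE_i$ is proper on $\mathbb R^N$ modulo constants. Among its minimisers, choose one at which the maximum is attained by the fewest indices.

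If the $E_i$ are not all equal, some maximal index $i$ is adjacent to a non-maximal index $j$. Decreasing $u_j$ slightly lowers $E_i$ and raises only $E_j$. This contradicts our choice.

*Uniqueness.* Given two solutions, compare (4) at a maximum of $u-u'$. This gives $\ell_*\le\ell_*'$, and so equality by symmetry. The maximum of $u-u'$ then propagates to neighbours, so $u=u'$. Continuity follows from uniqueness and the bounds, which we now prove.

*The bounds on $\ell_*$.* Put
$$w_i=e^{u_i},\qquad \eta=s(m+1)-\ell_*,\qquad f=(\eta-s1_D-\zeta)/\sqrt2.$$
By (3) and (4), we have pointwise
$$\Delta u\ge f,\qquad\Delta w\le fw.$$
Summing the first inequality gives $\eta\le(s|D|+1)/N=o(1)$. Evaluating the second at a maximum of $w$ gives $\eta\ge0$. With $v=-u\ge0$, it follows that
$$\Delta w\le\frac{2|D|}N\,w,\qquad\Delta v\le2\cdot1_D+\frac1N.\tag{5}$$

*The mean of $v$.* Let $H_t=e^{-t\Delta}$, which preserves positivity and constants. Put $\lambda=d/2$ and $t_0=2\log N$. By the spectral gap, every $h\ge0$ satisfies
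$$H_{t_0}h\le\bar h+e^{-\lambda t_0}\|h\|_2\le(1+1/N)\bar h.$$
By (2), $t_0|D|/N=o(1)$. The first inequality in (5) therefore gives
$$w\le e^{2t_0|D|/N}H_{t_0}w\le(1+o(1))\bar w.$$
Since $\max w=1$, we get $\bar w=1-o(1)$. The inequality $v\le(1-e^{-v})(1+v)$ now yields
$$\bar v\le o(1)\,(1+\max v).\tag{6}$$

*The maximum of $v$.* Proposition 5.1 gives $-\Delta1_D\le1-m1_D$. Hence $\frac{d}{dt}H_t1_D\le1-mH_t1_D$, and so
$$H_t1_D\le1/m+e^{-mt}.$$
The spectral gap and the bound $|D|\le e^{2m}$ also give
$$H_t1_D\le|D|/N+e^{m-\lambda t}.$$
Use the first bound for $t\le m/\lambda$ and the second afterwards. This gives
$$\int_0^{t_0}H_t1_D\,dt\le2/\lambda+o(1).$$
By the second inequality in (5),
$$v=H_{t_0}v+\int_0^{t_0}H_t\Delta v\,dt\le2\bar v+8/d+o(1).$$
Together with (6), this gives $\max v\le8/d+o(1)\le 9/d$. $\square$

## 7. The hyperbolic surface

### Quadrilaterals

Take weights $w_i>0$ and a parameter $\kappa\ge0$. To the crossing of curves $i$ and $j$, associate the rectangle in $\mathbb R^{2,1}$ with vertices
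$$(\pm w_j,\ \pm w_i,\ z_{ij}),\qquad z_{ij}=\sqrt{w_i^2+w_j^2+\kappa^2}.\tag{7}$$
Its radial projection is a quadrilateral in $\mathbb H^2$, which is ideal if $\kappa=0$. Curve $i$ runs along the axis $y=0$, and curve $j$ along the axis $x=0$.

Curve $i$ meets two sides orthogonally, at points that we call their midpoints. For $\kappa>0$, these sides have half-length $\operatorname{arcsinh}(w_i/\kappa)$, which does not depend on $j$. We can therefore glue the quadrilaterals, midpoint to midpoint, in the pattern of the system of Proposition 5.1. Call the result $X(w,\kappa)$.

In $X(w,\kappa)$, curve $i$ is a simple closed geodesic $\gamma_i$ of length
$$\ell_i=\sum_{j\sim i}2\operatorname{arcsinh}\frac{w_j}{\sqrt{w_i^2+\kappa^2}}.\tag{8}$$

Each quadrilateral splits into eight right triangles $AMO$, where $A$ is a corner, $M$ is the midpoint of an adjacent side, and $O$ is the centre. If $MO\subset\gamma_i$, the angle at $A$ is
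$$\theta_{ij}=\arctan\frac{\kappa w_j}{w_iz_{ij}}.$$

Consider a side crossed by $\gamma_i$, with midpoint $M$ on the hyperboloid. The two vectors (7) at its ends are
$$\sqrt{w_i^2+\kappa^2}\;M\pm w_i\nu,\tag{9}$$
where $\nu$ is the unit normal of $\gamma_i$. So when two adjacent quadrilaterals are developed in $\mathbb H^2$, their vectors at a common corner agree.

### Choosing the parameters

**The case $n\ge1$.** Take $\kappa=0$ and $w=e^u$, where $u$ is given by Lemma 6.1 with $\zeta=0$. The corner vectors are lightlike. By (9), they define horocycles that match across sides and so close up. Thus $X=X(w,0)$ is complete, of genus $g$ with $n$ cusps. By (4) and (8), every $\ell_i$ equals $\ell_*$.

**The case $n=0$.** There is one face, so all corners are identified to a single point. Its total angle is $4\sum_i\sum_{j\sim i}\theta_{ij}$. This increases strictly from $0$ to $2\pi V$ as $\kappa$ goes from $0$ to $\infty$.

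So there is a unique $\kappa(w)$ for which the total angle is $2\pi$. It depends continuously on $w$, and it is $O(1/g)$ for $w\in[1/2,1]^N$. The surface $X(w,\kappa(w))$ is a smooth closed hyperbolic surface of genus $g$.

For $\zeta\in[0,1/N]^N$, take $u$ from Lemma 6.1. Put $w=e^u$ and $\kappa=\kappa(w)$, and define
$$\zeta_i'=\sum_{j\sim i}\phi(u_j-u_i)-\ell_i.$$
By (8) and the bound $0<\phi'<2$,
$$0\le\zeta_i'\le(m+1)\kappa^2/w_i^2=O(m/g^2).$$
So $\zeta\mapsto\zeta'$ is a continuous self-map of the cube $[0,1/N]^N$. By Brouwer's theorem it has a fixed point. Let $X$ be the corresponding surface. By (4), every $\ell_i$ equals $\ell_*$.

### The positive relation

In both cases, each chamber in the universal cover of $X$ contains exactly one vertex of the tiling, finite or ideal. Assign to the chamber the vector (7) of that vertex. This assignment is equivariant. By (9), it jumps by $2w_i\nu$ across a lift of $\gamma_i$. Lemma 2.1 gives
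$$\sum_iw_i\,d\ell_{\gamma_i}=0\quad\text{at }X.\tag{10}$$

It remains to show that the $\gamma_i$ are exactly the systoles. We do this by comparing $X$ with the cusped surface $X_0=X(\mathbf 1,0)$.

### Lengths on $X_0$

In the upper half-plane, the tile of $X_0$ has vertices $0,1/\sqrt2,\sqrt2,\infty$. The midpoint of the side $(0,\infty)$ is $\sqrt{-1}$. The matrices $R,S,L$ carry this side and its midpoint to the other three sides and their midpoints. So the holonomy of a closed walk is conjugate to the matrix of its word.

Pure words represent peripheral loops, and powers of $S$ represent multiples of the $\gamma_i$. By goodness and (1), every other closed walk has trace greater than $T$. Thus a nontrivial, nonperipheral loop on $X_0$ that is not homotopic to a multiple of some $\gamma_i$ has length at least
$$2\operatorname{arccosh}(T/2)\ge(1+\varepsilon)ms-o(1).\tag{11}$$

### Comparing $X$ with $X_0$

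For $\kappa>0$, let $r$ be the distance to $A$ within each triangle $AMO$. This is a continuous 1-Lipschitz function on $X(w,\kappa)$.

**Lemma 7.1.** *There is $\delta=\delta(\varepsilon)>0$ with the following property. If $w\in[1-\delta,1]^N$ and $\kappa\le\delta$, then there is a homeomorphism $\Psi$ from $X(w,\kappa)$, with the corners removed, onto $X_0$ that preserves each $\gamma_i$. It stretches lengths of paths by a factor of at most $1+\varepsilon/2$. This bound holds everywhere if $\kappa=0$, and on $\{\sinh r\ge1/\delta\}$ if $\kappa>0$.*

*Proof.* On a triangle with $MO\subset\gamma_i$, take polar coordinates $(r,\theta)$ at $A$, with $\theta=0$ on $AM$. Put $\rho=\kappa\sinh r$ and $t=\theta/\kappa$. The metric becomes
$$\frac{d\rho^2}{\rho^2+\kappa^2}+\rho^2dt^2,\qquad0\le t\le t_{ij}:=\theta_{ij}/\kappa.$$
The side $MO$ satisfies $\tanh r\cos\theta=\tanh|AM|$, which reads
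$$\rho^{-2}=w_i^{-2}\cos^2(\kappa t)-\kappa^{-2}\sin^2(\kappa t).$$
These formulas extend smoothly to $\kappa=0$. There they describe the triangle with ideal vertex $A$, in half-plane coordinates $(t,1/\rho)$.

Put $\sigma=t/t_{ij}\in[0,1]$. The triangle is then $\{0<\rho\le h(\sigma)\}$. As $(w_i,w_j,\kappa)\to(1,1,0)$, we have $t_{ij}\to1/\sqrt2$, and $h$ converges in $C^1$ to $h_0(\sigma)=(1-\sigma^2/2)^{-1/2}$.

Fix a smooth function $\psi$ equal to 0 on $[0,1/3]$ and to 1 on $[2/3,\infty)$. Define
$$\Psi(\sigma,\rho)=\big(\sigma,\ \rho+\psi(\rho)(h_0(\sigma)-h(\sigma))\big).$$
These maps agree on common sides:

- along $AM$, because $h(0)=w_i$ on both sides;
- along $AO$, because $h(1)=\sqrt{w_i^2+w_j^2}$ on both sides;
- along $MO$, by reflection symmetry.

For small $\delta$, the length bound on $\{\rho\ge1/3\}$ follows from $C^1$ convergence on a compact set. On $\{\rho\le1/3\}$, the map is the identity in the coordinates $(\sigma,\rho)$. The formula for the metric gives the bound there wherever $\kappa\le\delta\rho$. $\square$

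We now fix $d\ge\max(20,9/\delta)$. By Lemma 6.1, Lemma 7.1 applies to $X$.

Let $\alpha$ be a closed geodesic on $X$ of length at most $\ell_*$. If $n=0$, then $\alpha$ meets $\Gamma$, because the complement of $\Gamma$ is a disc. On $\Gamma$ we have
$$r\ge\operatorname{arcsinh}\frac1{2\kappa}\ge\log g-O(1).$$
Since $\ell_*\le\log g$, it follows that $r\ge\frac12\log g-O(1)$ all along $\alpha$.

So, for every $n$, the loop $\Psi(\alpha)$ is defined and has length at most $(1+\varepsilon/2)s(m+1)$. It is nontrivial and nonperipheral. By (11), it is homotopic to a multiple of some $\gamma_i$. Hence $\alpha=\gamma_i$.

### Proof of Theorem C(2)

The systoles of $X$ are exactly $\gamma_1,\dots,\gamma_N$. By (10), $X$ is a critical point.

Suppose that there were a relation independent of (10). A suitable combination of the two would be a nonzero nonnegative relation supported on a proper subfamily. That subfamily would fill, by Lemma 2.2. But Euler's formula shows that a filling family with only double crossings has at least $2g-2+n'=V$ crossings, and every proper subfamily has fewer. So the index is $N-1$.

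Finally,
$$\operatorname{sys}(X)\sim(1-2\varepsilon)\ell,\qquad N\sim\frac{4g}m\sim\frac{2c_0\,g}{(1-2\varepsilon)\ell}.$$
Letting $\varepsilon\to0$ sufficiently slowly along the sequence completes the proof. $\square$

## 8. Proofs of Theorems A and B

We use two known bounds on the systole:

- $\operatorname{sys}\le2\log g+8$ for $g\ge1$ (Fanoni–Parlier [FP]);
- $\operatorname{sys}\le4\operatorname{arccosh}\frac{6g-6+3n}n$ for $n\ge2$ (Schmutz [S1]).

Together they give $\operatorname{sys}=O\big(\log(2+\frac g{n+1})\big)$ for all $(g,n)$. They also give $\operatorname{sys}\le2\Lambda(g,n)+O(1)$ when $g\ge n'$.

*Proof of Theorem A.* Both lower bounds follow from these estimates, Theorem C(1), and the fact that every index is at least 1.

The asymptotic upper bound is Theorem C(2) with $\ell=\Lambda(g,n)$. It implies the uniform upper bound when $g/(n+1)$ exceeds a universal constant. In the remaining range the logarithm is bounded. There it suffices to note that a global maximum of $\operatorname{sys}$ is a critical point, of index at most $6g-6+2n$. $\square$

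*Proof of Theorem B.* Lemma 3.1 gives the lower bound on $\operatorname{Fill}(g)$.

The spine is a countable union of sets on which the set of systoles is fixed. On each such set, the differences $\ell_\gamma-\ell_{\gamma'}$ between systoles vanish. By Proposition 3.2, the differentials of these differences have rank at least $(c_0-o(1))g/\log g$ at every point of the set. So each set is locally contained in a submanifold of at least that codimension. This proves the lower bound on $\operatorname{codim}\mathcal P_g$.

For the upper bounds, take $X$ from Theorem C(2) with $n=0$ and $\ell=\log g$. Its $N=(2c_0+o(1))g/\log g$ systoles fill, so $\operatorname{Fill}(g)\le N$.

Up to scale, the differentials of these systoles satisfy only one relation, and its coefficients have nonzero sum. Hence the equations $\ell_{\gamma_1}=\dots=\ell_{\gamma_N}$ define a submanifold of codimension $N-1$ near $X$. Close to $X$, all other closed geodesics remain strictly longer, so this submanifold lies in $\mathcal P_g$. Thus $\operatorname{codim}\mathcal P_g\le N-1$. $\square$

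## References

- [Ak] H. Akrout, *Singularités topologiques des systoles généralisées*, Topology 42 (2003).
- [AII] N. An, F. Ihringer, I. Irmer, *Small genus, small index critical points of the systole function*, arXiv:2504.17316.
- [APP] J. Anderson, H. Parlier, A. Pettet, *Small filling sets of curves on a surface*, Topology Appl. 158 (2011).
- [Bo] B. Bollobás, *A probabilistic proof of an asymptotic formula for the number of labelled regular graphs*, European J. Combin. 1 (1980).
- [BM] R. Brooks, E. Makover, *Random construction of Riemann surfaces*, J. Differential Geom. 68 (2004).
- [Ca] Y. Cai, *A note on surfaces with large systoles*, arXiv:2608.26660.
- [C1] C. Chen, *Index gap of the systole function*, arXiv:2309.05801.
- [ES] P. Erdős, H. Sachs, *Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl*, Wiss. Z. Univ. Halle 12 (1963).
- [FP] F. Fanoni, H. Parlier, *Systoles and kissing numbers of finite area hyperbolic surfaces*, Algebr. Geom. Topol. 15 (2015).
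- [FB1] M. Fortier Bourque, *Hyperbolic surfaces with sublinearly many systoles that fill*, Comment. Math. Helv. 95 (2020).
- [FB2] M. Fortier Bourque, *The dimension of Thurston's spine*, arXiv:2211.08923.
- [Fr] J. Friedman, *A proof of Alon's second eigenvalue conjecture and related problems*, Mem. Amer. Math. Soc. 195 (2008).
- [GWW] Y. Gao, J. Wang, Z. Wang, *Shortest filling geodesics on hyperbolic surfaces*, arXiv:2506.12465.
- [Go] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).
- [IM] I. Irmer, O. Mathieu, *Small systole sets and Coxeter groups*, arXiv:2310.15531.
- [M1] O. Mathieu, *Estimating the dimension of Thurston spine*, arXiv:2310.15618.
- [M2] O. Mathieu, *Filling surfaces with very few systoles*, arXiv:2606.28954.
- [Pe] R. Penner, *The decorated Teichmüller space of punctured surfaces*, Comm. Math. Phys. 113 (1987).
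- [PW] B. Petri, A. Walker, *Graphs of large girth and surfaces of large systole*, Math. Res. Lett. 25 (2018).
- [Ri] G. Riera, *A formula for the Weil–Petersson product of quadratic differentials*, J. Anal. Math. 95 (2005).
- [S1] P. Schmutz, *Congruence subgroups and maximal Riemann surfaces*, J. Geom. Anal. 4 (1994).
- [S2] P. Schmutz Schaller, *Systoles and topological Morse functions for Riemann surfaces*, J. Differential Geom. 52 (1999).
- [Th] W. Thurston, *A spine for Teichmüller space*, preprint (1985).
- [Wo] S. Wolpert, *The Fenchel–Nielsen deformation*, Ann. of Math. 115 (1982).
- [Xu] N. H. Xuong, *How to determine the maximum genus of a graph*, J. Combin. Theory Ser. B 26 (1979).
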